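\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bU}{\boldsymbol U}
\newcommand{\bv}{\boldsymbol v}
\newcommand{\bB}{\boldsymbol B}
\newcommand{\bmo}{\boldsymbol m}
\newcommand{\diag}{\operatorname{diag}}
\allowdisplaybreaks

\begin{document}

\title[Ill-posedness and a convergence barrier for RMHD]
{Ill-posedness inside the admissible state set and a convergence barrier for schemes for relativistic magnetohydrodynamic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Physical-constraints-preserving (PCP) schemes keep numerical solutions of relativistic magnetohydrodynamics (RMHD) in the admissible state set $\mathcal G$. This paper shows that neither they nor other schemes can converge uniformly on any H\"older class of solutions, even in one dimension and arbitrarily close to a constant state. Near every rest state whose Alfv\'en speed exceeds its sound speed, and for every $\alpha<1$, two sequences of $C^\infty$ solutions are constructed. They are uniformly small in $C^\alpha$, their initial data have a common limit, and they converge to two different solutions. Both limits are isentropic, conserve energy, and are locally Lipschitz off one straight line. The mechanism is an infinite cascade in which the parametric decay of Alfv\'en waves alternates with the nonlinear generation of low-frequency sound.

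As a consequence, there is a single smooth solution on the real line, small in $C^\alpha$, for which every explicit scheme of the usual kind makes an error of fixed size, however fine the mesh. The results fail for $\alpha=1$, and they also hold for non-relativistic ideal MHD.
\end{abstract}

\maketitle

\section{Introduction}

In one space dimension, with the speed of light equal to one, the special RMHD equations are
\begin{equation}\label{eq:RMHD}
\bU_t+\boldsymbol F(\bU)_x=\boldsymbol 0,\qquad B_1=\text{const},
\end{equation}
where
\begin{align*}
\bU&=(D,\bmo,\bB,E)^\top,\\
\boldsymbol F&=\big(Dv_1,\ v_1\bmo-B_1(W^{-2}\bB+(\bv\cdot\bB)\bv)+p_{tot}\boldsymbol e_1,\ v_1\bB-B_1\bv,\ m_1\big)^\top .
\end{align*}
Here $D=\rho W$, $\bmo=(\rho hW^2+|\bB|^2)\bv-(\bv\cdot\bB)\bB$ and $E=\rho hW^2-p_{tot}+|\bB|^2$. The Lorentz factor is $W=(1-|\bv|^2)^{-1/2}$, and $p_{tot}=p+\frac12(W^{-2}|\bB|^2+(\bv\cdot\bB)^2)$. The enthalpy is given by $\rho h=\rho+\Gamma p/(\Gamma-1)$ with $\Gamma\in(1,2]$. The admissible state set is
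$$\mathcal G=\{\bU:\ \rho>0,\ p>0,\ |\bv|<1\}.$$

Wu and Tang \cite{WT} proved that $\mathcal G$ is convex and constructed the first provably PCP schemes for RMHD. Later work has treated several dimensions \cite{WS}, constrained transport for non-relativistic MHD \cite{PW}, and fully discrete entropy inequalities for related systems \cite{CWY,XW}. The purpose of preserving these structures is to obtain solutions that can be trusted when the flow is rough, above all at low plasma-beta. One would therefore like to know whether some scheme has an error bound that does not involve derivatives of the solution. Such bounds exist for scalar conservation laws \cite{Kuz}. For systems, the classical convergence theorem \cite{Strang} concerns a fixed smooth solution. Computations suggest that convergence can be very slow for one-dimensional MHD \cite{Tor} and can fail for multidimensional flows \cite{FKMT}.

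The question is tied to the well-posedness of the equations. In one dimension there is a complete theory for data of small total variation, see \cite{BB,BG} and the survey \cite{Bre}. Lipschitz solutions are unique among entropy solutions \cite{Daf,DiP}. For genuinely nonlinear $2\times2$ systems, the Glimm--Lax construction has a unique limit for fractional Sobolev data \cite{CFK}. In the opposite direction, Chen, Vasseur and Yu \cite{CVY} used convex integration to obtain non-unique continuous solutions of certain $2\times2$ systems. They asked whether a convex entropy or an inviscid limit could restore uniqueness. Convex integration also yields H\"older solutions of three-dimensional incompressible MHD \cite{GS}. Non-uniqueness of weak solutions does not by itself obstruct computation, since a scheme might ignore the extra solutions. An obstruction arises when the extra solutions are limits of smooth ones.

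This paper shows that this happens for RMHD. Its contributions are the following.
\begin{enumerate}
\item {\bf Discontinuity of the classical solution map.} For every $\alpha<1$, smooth solutions that are small in $C^\alpha$, and whose data are arbitrarily close in $C^\alpha$, can be a fixed distance apart in $L^1$ at a fixed time (Theorem \ref{thm:main}).
\item {\bf Non-uniqueness among limits of smooth solutions.} One small $C^\alpha$ datum has two such limits. They contain no shock, produce no entropy, and stay in a compact subset of $\mathcal G$.
\item {\bf A barrier for all schemes.} On every mesh, the worst error over smooth solutions in a small H\"older ball is bounded below by a constant independent of the scheme and the mesh (Theorem \ref{thm:barrier}). One solution on $\R$ defeats all explicit translation-invariant schemes at once (Theorem \ref{thm:universal}).
\end{enumerate}

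Several ingredients have a history. The amplifier is the parametric decay of an Alfv\'en wave, found by Galeev and Oraevskii \cite{GO} and studied for RMHD in \cite{II}. The conversion to lower frequency is Westervelt's parametric array \cite{Wes}. Non-uniqueness through infinitely many resonances goes back to the linear examples of Colombini, Jannelli and Spagnolo \cite{CJS}. Resonant growth in conservation laws was studied by Joly, M\'etivier and Rauch \cite{JMR}. Cascades from infinite frequency have recently been used for viscous incompressible fluids \cite{CP,Dai}. The wave decomposition below follows John \cite{John}, and the control of high frequencies by a weak norm is in the spirit of Guo and Strauss \cite{GuS}. The new point is to run such a cascade inside a physical quasilinear hyperbolic system while every finite truncation remains a smooth solution on a fixed time interval.

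Section \ref{sec:inst} states and proves the instability theorem. Section \ref{sec:schemes} draws the consequences for schemes, and Section \ref{sec:con} records what remains open.

\section{Instability inside the admissible state set}\label{sec:inst}

Let $\bU_b\in\mathcal G$ be a state with $\bv=\boldsymbol 0$ and $\bB=(B_1,0,0)$, $B_1>0$. Assume that its sound and Alfv\'en speeds satisfy
\begin{equation}\label{eq:lowbeta}
c_s^2:=\frac{\Gamma p}{\rho h}<c_A^2:=\frac{B_1^2}{\rho h+B_1^2}.
\end{equation}
This holds whenever the plasma-beta is low enough.

\begin{theorem}[Instability and non-uniqueness]\label{thm:main}
Let $\alpha\in(0,1)$, $T>0$ and $\varepsilon_0>0$. There are two sequences $\bU^{\rm I}_m$, $\bU^{\rm II}_m$ of $C^\infty$ solutions of \eqref{eq:RMHD} on $[0,T]\times\R$ with the following properties.
\begin{enumerate}
\item[(i)] They take values in $\mathcal G$, have the same $B_1$ and specific entropy as $\bU_b$, and equal $\bU_b$ outside a fixed compact set. Their distance from $\bU_b$ in $C^\alpha([0,T]\times\R)$ is at most $\varepsilon_0$.
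\item[(ii)] They converge in $C^\alpha([0,T]\times\R)$ to weak solutions $\bU^{\rm I}$ and $\bU^{\rm II}$. These equal $\bU_b$ for $x\le-c_At$ and are locally Lipschitz for $x>-c_At$.
\item[(iii)] The initial data of $\bU^{\rm I}_m$ and $\bU^{\rm II}_m$ agree outside an interval $(0,x_m)$ with $x_m\to0$. In particular $\bU^{\rm I}(0)=\bU^{\rm II}(0)$.
\item[(iv)] $\bU^{\rm I}(t)\ne\bU^{\rm II}(t)$ for every $t\in(0,T]$.
\end{enumerate}
\end{theorem}

Being uniform limits of smooth solutions, $\bU^{\rm I}$ and $\bU^{\rm II}$ satisfy every entropy inequality with equality. The theorem is false for $\alpha=1$, because the energy estimate makes solutions with a common Lipschitz bound depend continuously on their data in $L^2$.

The solution $\bU^{\rm I}$ is a simple wave made of infinitely many packets, called \emph{pumps}. They travel to the left at the fastest characteristic speed, and their frequencies increase towards the line $x=-c_At$. Every other wave, called a \emph{signal}, moves to the right relative to the pumps. It therefore meets them in order of decreasing frequency and never returns to an earlier one. Each pump amplifies a signal at its own frequency. In the gap before the next pump, the self-interaction of that signal creates the seed for the next amplification.

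\subsection{Reduction to four equations}

Consider a smooth system
\begin{equation}\label{eq:sys}
u_t+f(u)_x=0
\end{equation}
near $u=0\in\R^4$. Let $\lambda_j$ be its eigenvalues and $r_j,l_j$ its right and left eigenvectors, with $l_i\cdot r_j=\delta_{ij}$. At $u=0$ put $b_{jk}=l_j\cdot f''(r_1,r_k)$ and $g_j=l_j\cdot f''(r_j,r_j)$. The proof uses only the conditions
\begin{equation}\label{eq:H}
\begin{gathered}
0=\lambda_1(0)<\lambda_2(0)<\lambda_3(0)<\lambda_4(0),\qquad g_2\ne0,\qquad g_4=0,\\
b_{11}=b_{22}=b_{33}=b_{44}=b_{23}=b_{32}=0,\qquad b_{24}b_{42}<0<b_{34}b_{43}.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:red}
Consider the states near $\bU_b$ that have $v_3=B_3=0$ and the same $B_1$ and specific entropy as $\bU_b$. For these states, the equations for $E,m_1,m_2,B_2$ form a closed system whose smooth solutions solve \eqref{eq:RMHD}. In the coordinate $x+c_At$ this system has the form \eqref{eq:sys} and satisfies \eqref{eq:H}.
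\end{lemma}

\begin{proof}
With $\mathsf E=v_1B_2-v_2B_1$ one has
$$E=\rho hW^2-p+\tfrac12(B_1^2+B_2^2+\mathsf E^2),\quad m_1=\rho hW^2v_1+B_2\mathsf E,\quad m_2=\rho hW^2v_2-B_1\mathsf E .$$
The fluxes of $E,m_1,m_2,B_2$ are
$$m_1,\qquad \rho hW^2v_1^2+p+\tfrac12(B_2^2-B_1^2+\mathsf E^2),\qquad \rho hW^2v_1v_2-B_1B_2,\qquad \mathsf E .$$
On the isentrope, $p$ is a function of $\mathcal E=\rho h-p$, with $d\mathcal E=h\,d\rho$, $p'=c_s^2$ and $p''=c_s^2(\Gamma-1-c_s^2)/(\rho h)>0$. So the four equations close.

The equations for $m_3,B_1,B_3$ hold trivially. Projecting the energy--momentum equations on the four-velocity $\mathsf u^\mu$ and using the induction equation gives $\partial_\mu(\mathcal E\mathsf u^\mu)+p\,\partial_\mu\mathsf u^\mu=0$, see \cite{Ani}. On the isentrope this reads $h\,\partial_\mu(\rho\mathsf u^\mu)=0$, which is the equation for $D$.

Now evaluate all coefficients at $\bU_b$. Put $\varpi=\rho h+B_1^2$ and $u=(E-E_b,\,m_1,\,m_2/\sqrt\varpi,\,B_2)$. Up to constants and cubic terms, the flux is
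\begin{align*}
f_1&=u_2,\\
f_2&=c_s^2u_1+\tfrac12p''u_1^2+\tfrac{1-c_s^2}{\rho h}u_2^2+\big(\tfrac{1+c_s^2}2c_A^2-c_s^2\big)u_3^2+\tfrac{1-c_s^2}2u_4^2,\\
f_3&=-c_Au_4+u_2u_3/\varpi,\\
f_4&=-c_Au_3+\big(u_2u_4+c_A(1+c_s^2)u_1u_3\big)/\varpi .
\end{align*}
The speeds at $u=0$ are $-c_A<-c_s<c_s<c_A$, with
$$r_1=(0,0,1,1),\qquad r_{2,3}=(1,\mp c_s,0,0),\qquad r_4=(0,0,-1,1).$$
The vanishing conditions in \eqref{eq:H} follow from the symmetry $(u_3,u_4)\mapsto-(u_3,u_4)$. The remaining coefficients are
$$-b_{24}=b_{34}=\frac{(1+c_s^2)(1-c_A^2)}{2c_s},\qquad b_{42}=b_{43}=\frac{c_A(1+c_s^2)}{2\varpi},$$
$$g_2=-\frac1{2c_s}\Big(p''+\frac{2c_s^2(1-c_s^2)}{\rho h}\Big).$$
The change of coordinate adds $c_A$ to every speed and leaves $f''$ unchanged.
\end{proof}

\begin{remark}\label{rem:mhd}
For non-relativistic ideal MHD with $p\propto\rho^\gamma$, $\gamma>1$, take $u=(\rho-\rho_b,m_1,m_2/\sqrt{\rho_b},B_2)$. The same computation gives $-b_{24}=b_{34}=1/(2c_s)$, $b_{42}=b_{43}=c_A/(2\rho_b)$ and $g_2\neq0$. Thus \eqref{eq:H} holds when $c_s<c_A$, and all results of this paper apply to that system too.
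\end{remark}

By Lemma \ref{lem:red} and the scaling $(t,x)\mapsto(ct,cx)$, it suffices to treat \eqref{eq:sys} under \eqref{eq:H} with $T=2$. Two standard facts will be used, see \cite{Maj,John}. A smooth solution can be continued as long as $u$ stays small and $u_x$ stays bounded. The solution to the left of a $1$-characteristic depends only on the data to the left of its foot.

\subsection{Characteristic coordinates}

From now on the indices $j,k,l$ of signal components run over $\{2,3,4\}$. Set
$$\nu_j=(\lambda_j-\lambda_1)^{-1},\qquad \nu_j^0=\nu_j(0),\qquad e_j=\nu_jr_j,$$
so that $\nu_2^0>\nu_3^0>\nu_4^0>0$. Define the matrices
$$P_{jk}=\nu_j^{-1}l_j\cdot\big((e_k\cdot\nabla)r_1-(r_1\cdot\nabla)e_k\big),\qquad P^c_{jk}=-l_j\cdot(r_1\cdot\nabla)r_k .$$
Multiply each $r_k$ by a scalar function so that $P^c_{kk}(0)=0$. At $u=0$ one has $\nabla\lambda_i\cdot r_1=b_{ii}=0$ for all $i$, and
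$$l_j\cdot(r_k\cdot\nabla)r_1=-\frac{b_{jk}}{\lambda_j},\qquad l_j\cdot(r_1\cdot\nabla)r_k=\frac{b_{jk}}{\lambda_k-\lambda_j}\quad(j\ne k).$$
Hence $P(0)=P^c(0)$, the diagonal is zero, and the other entries are $b_{jk}/(\lambda_j-\lambda_k)$. By the signs in \eqref{eq:H}, the eigenvectors can be multiplied by constants so that
\begin{equation}\label{eq:P0}
P(0)=P^c(0)=P_0:=\begin{pmatrix}0&0&1\\0&0&\beta\\1&-\beta&0\end{pmatrix},\qquad \beta\in\R .
\end{equation}
The symmetric part of $P_0$ has norm one, and $\diag(1,-1,-1)P_0$ is antisymmetric.

Let $R(s)$ be the integral curve of $r_1$ with $R(0)=0$. Define the \emph{signal} $z(u)=(z_2,z_3,z_4)$ by
$$u=R(s)+\sum_kz_k\,e_k(R(s)).$$
It vanishes exactly on the curve $R$.

For a smooth solution, let $x=X(\xi,t)$ be the $1$-characteristic with $X(\xi,0)=\xi$, and put $J=X_\xi$. Unless stated otherwise, the independent variables are now $(\xi,t)$. System \eqref{eq:sys} becomes $Ju_t+(f'(u)-\lambda_1)u_\xi=0$. It can therefore be written as
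\begin{equation}\label{eq:dec}
u_t=\sum_ky_ke_k,\qquad u_\xi=\eta\,r_1-J\sum_k\nu_ky_ke_k,
\end{equation}
which defines $y=(y_2,y_3,y_4)$ and $\eta$. Put $\mathcal A=J\diag(\nu_j)$.

\begin{lemma}\label{lem:eqs}
One has $z_t=y+O(|z||y|)$ and
\begin{align}
y_\xi+\mathcal Ay_t&=\eta P_1(u)y+JQ_1(u)[y,y],\label{eq:y}\\
z_\xi+\mathcal Az_t&=\eta P_2(u)z+JQ_2(u)[y,z],\label{eq:z}\\
\eta_t&=\eta\,c_1(u)\cdot y+JQ_3(u)[y,y],\label{eq:eta}\\
J_t&=\eta\,\nabla\lambda_1\cdot r_1-J\,c_2(u)\cdot y.\label{eq:J}
\end{align}
All coefficients are smooth, the $Q_i$ are bilinear, $(c_2)_k=\nu_k\nabla\lambda_1\cdot e_k$, and $P_1(0)=P_2(0)=P_0$.
\end{lemma}

\begin{proof}
Equation \eqref{eq:J} is the identity $J_t=\partial_\xi\lambda_1$. Equating the mixed derivatives in \eqref{eq:dec} gives \eqref{eq:eta} and
$$y_\xi+(\mathcal Ay)_t=\eta Py+J\,O(|y|^2).$$
This yields \eqref{eq:y}, because $\nabla\lambda_1\cdot r_1$ vanishes at $u=0$.

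Next, \eqref{eq:dec} gives
$$z_{j,\xi}+J\nu_jz_{j,t}=\eta\,r_1\cdot\nabla z_j+J\sum_k(\nu_j-\nu_k)y_k\,e_k\cdot\nabla z_j .$$
On $R$ one has $r_1\cdot\nabla z_j=0$ and $e_k\cdot\nabla z_j=\delta_{jk}$. Commuting the two vector fields shows that $e_k\cdot\nabla(r_1\cdot\nabla z_j)=P_{jk}$ on $R$. This proves \eqref{eq:z} and the formula for $z_t$.
\end{proof}

\subsection{One stage of the cascade}

Fix an integer $M\ge100$ with $M>12/(1-\alpha)$, and put $\theta=3/M$ and $N=10M$. Let $\omega_0$ be large and $\omega_k=\omega_0^{M^k}$ for $k\ge-1$. To each frequency $\omega=\omega_k$ attach the parameters
\begin{equation}\label{eq:par}
\begin{gathered}
L=\omega^{-\theta},\qquad \ell=\omega^{-2\theta},\qquad a=\omega^{-1+3\theta},\\
\Omega=\omega^{1+2\theta},\qquad \epsilon=\omega^{-10},\qquad d=\frac{\pi}{\omega(\nu_2^0-\nu_4^0)},
\end{gathered}
\end{equation}
written with the index $k$ when needed. Constants $C$ depend only on $f$ and $M$. The symbol $o(1)$ refers to $\omega_0\to\infty$ and is uniform in $k$.

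Let $\xi_k=\sum_{i\ge k}(L_i+\ell_i)$, so that $\xi_k\le2L_k$. Stage $k$ occupies the interval $I=[\xi_-,\xi_+]=[\xi_{k+1},\xi_k]$. It consists of a \emph{gap} $[\xi_-,\xi_*]$ of length $L$, followed by an interval of length $\ell$ that holds the pump.

Let $\chi_0$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. The pump with $n$ bumps is
$$\sigma(\xi)=\sigma_{k,n}(\xi)=a\sum_{i=0}^{2n-1}(-1)^i\chi_0\Big(\frac{\xi-\xi_*-id}{Ld}\Big),\qquad 0\le n\le\bar n:=\Big\lceil\frac1{2a}\log\frac{\epsilon_k}{\epsilon_{k+1}^2}\Big\rceil .$$
It is a smoothed square wave. Put $V(\xi)=\int_{\xi_-}^\xi|\sigma'|$, so that $V(\xi_+)=2an$. Then $2\bar nd\le\ell/2$ and
\begin{equation}\label{eq:sig}
V\le C\log\omega,\qquad |\sigma'|\le C\omega^{4\theta},\qquad \int|\sigma''|\le C\omega^{1+\theta}\log\omega .
\end{equation}

Norms are taken in $t$ at fixed $\xi$. The norm of $L^2(0,2)$ is written $\|\cdot\|$. Functions supported in $(0,2)$ are extended by zero, and
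$$\|\phi\|_{s,\Lambda}=\|(1-\Lambda^{-2}\partial_t^2)^{s/2}\phi\|_{L^2(\R)}.$$
A datum $u_0\in C_c^\infty(0,\xi_k)$ is called \emph{prepared at level $k$} if its solution is smooth for $t\in[0,2]$ and satisfies the following conditions on the line $\xi=\xi_k$:
\begin{itemize}
\item[(P1)] $z$ has compact support in $(0,2\nu_2^0\xi_k]$;
\item[(P2)] $\frac12\epsilon_k\le\|z_2\|\le\|z\|\le2\epsilon_k$;
\item[(P3)] $\|y\|_{H^1}\le\omega_k^{-7}$;
\item[(P4)] $\|z\|_{-N,\Omega_{k-1}}\le\omega_{k-1}^{2/3}\epsilon_k^2$.
\end{itemize}
Condition (P4) says that the low frequencies of the signal are only of quadratic size.

\begin{theorem}[One stage]\label{thm:stage}
Let $\omega_0$ be large enough and $k\ge0$. If $u_0$ is prepared at level $k+1$, then $u_0+R(\sigma_{k,n})$ is prepared at level $k$ for some $n\le\bar n$. Its solution satisfies $|y|\le2\omega_k^{-7}$ for $\xi\ge\xi_{k+1}$.
\end{theorem}

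\begin{proof}
The argument rests on Lemmas \ref{lem:cont}--\ref{lem:low}, which are proved after it. Write $\hat\epsilon=\epsilon_{k+1}=\epsilon^M$, and let $u^n$ be the solution with datum $u_0+R(\sigma_{k,n})$. Call $n$ \emph{regular} if $u^n$ is smooth for $t\in[0,2]$ and $|y|\le\omega^{-6}$ for $\xi\ge\xi_-$. For regular $n$ put $S_n=\sup_I\|z\|$.
\begin{enumerate}
\item By Lemma \ref{lem:cont}, $n=0$ is regular. By \eqref{eq:en}, $S_0\le C\hat\epsilon<\epsilon$.
\item Let $n<\bar n$ be regular with $S_n<\epsilon$. Lemma \ref{lem:energy} gives $|y|\le\|y\|_{H^1}\le\omega^{-7}$ on $I$. Lemma \ref{lem:cont}, applied at $\xi_\circ=\xi_*+2nd$, shows that $n+1$ is regular. The solutions $u^n$ and $u^{n+1}$ agree for $\xi\le\xi_\circ$. On $[\xi_\circ,\xi_+]$ there is only one bump, so by \eqref{eq:en} the norm $\|z\|$ of $u^{n+1}$ changes there only by a factor $1+o(1)$.
\item Lemma \ref{lem:growth} says that $\bar n$ cannot be regular with $S_{\bar n}\le2\epsilon$. Hence there is a first $n\le\bar n$ with $S_n\ge\epsilon$, and this $n$ is regular. By step (2), both $S_n$ and $\|z(\xi_+)\|$ equal $(1+o(1))\epsilon$.
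\item For this $n$, identity \eqref{eq:MR} gives $2\|z_2\|^2-\|z\|^2=o(\epsilon^2)$ at $\xi_+$, which proves (P2). Conditions (P1), (P3) and (P4) are contained in Lemmas \ref{lem:cont}, \ref{lem:energy} and \ref{lem:low}. The bound on $y$ for $\xi\ge\xi_+$ follows from Lemma \ref{lem:cont} with $\xi_\circ=\xi_+$. \qedhere
\end{enumerate}
\end{proof}

The lemmas below use the notation of this proof. For $\xi\ge\xi_-$ put $\bar u(\xi)=R(\sigma(\xi))$ and $w=u-\bar u$. A bar on a function of $u$ means evaluation at $\bar u$. By \eqref{eq:H},
\begin{equation}\label{eq:bar}
\bar\lambda_1=O(a^2),\qquad \partial_\xi\bar\lambda_1=O(a|\sigma'|),\qquad \bar\nu_j=\nu_j^0+O(a^2).
\end{equation}
Set $\kappa(\xi)=a|\sigma'|+\omega^{-5}$. Then $\kappa\le C\omega^{-1+7\theta}$ and $\int_I\kappa=o(1)$.

\begin{lemma}[Pointwise bounds and continuation]\label{lem:cont}
{\rm(i)} On a line $\xi\ge\xi_-$ where $|y|\le\omega^{-6}$ up to some time $t\le 2$, one has up to that time
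\begin{equation}\label{eq:pt}
|w|\le C\omega^{-6},\qquad |\eta-\sigma'|\le\omega^{-5},\qquad |J-1|+|J_t|\le C\kappa .
\end{equation}
If $n$ is regular and $\xi\in I$, then $z$ and $y$ have compact support in $(0,2\nu_2^0\xi]\subset(0,1)$.

{\rm(ii)} Let $\xi_\circ\in I$ have at most one bump to its right. Suppose that for $x\le\xi_\circ$ the datum agrees with that of a solution which is smooth for $t\in[0,2]$ and has $|y|\le\omega^{-7}$ on $\xi=\xi_\circ$. Then the solution is smooth for $t\in[0,2]$, and $|y|\le2\omega^{-7}$ for $\xi\ge\xi_\circ$.
\end{lemma}

\begin{proof}
(i) At $t=0$ one has $w=0$, $y=0$, $\eta=\sigma'$ and $J=1$. The bound on $w$ follows from \eqref{eq:dec}. Equations \eqref{eq:eta}--\eqref{eq:J} are linear in $(\eta,J)$ with bounded coefficients, so $|\eta|+|J|\le C(1+|\sigma'|)$. Inserting this bound in them, and using $\nabla\lambda_1\cdot r_1=O(|u|)$, gives the rest of \eqref{eq:pt}.

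In particular the entries of $\mathcal A$ lie in $(\frac12\nu_4^0,2\nu_2^0)$. Equation \eqref{eq:z} is linear and homogeneous in $z$, and $z=0$ at $t=0$. Together with (P1) at $\xi_-$, this gives the support of $z$, and hence that of $y$.

(ii) The two solutions agree for $\xi\le\xi_\circ$. Assume that $|y|\le3\omega^{-7}$ for $\xi\ge\xi_\circ$ up to some time. Follow the curve $dt/d\xi=J\nu_j$ backwards. Within a $\xi$-distance $C$ it reaches either $\xi=\xi_\circ$ or $t=0$. By \eqref{eq:y} and \eqref{eq:pt},
$$|y_j|\le\omega^{-7}+C(a+\omega^{-5})\,3\omega^{-7}.$$
Hence $|y|\le2\omega^{-7}$, and by continuity this bound persists. So $u$ stays small and $u_x=u_\xi/J$ stays bounded, and the solution continues to $t=2$.
\end{proof}

\begin{lemma}[Energy estimates]\label{lem:energy}
Let $n$ be regular, and let $\zeta$ be either $z$ or $(y,y_t)$. On $I$,
\begin{gather}
\frac d{d\xi}\|\zeta\|^2=4\sigma'\langle\zeta_2,\zeta_4\rangle+O(\kappa)\|\zeta\|^2,\label{eq:en}\\
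\frac d{d\xi}\big(2\|z_2\|^2-\|z\|^2\big)=O(\kappa)\|z\|^2,\label{eq:MR}\\
\sup_{[\xi_-,\xi]}\|\zeta\|\le2\|\zeta(\xi_-)\|+C\sqrt{\log\omega}\,\sup_{[\xi_-,\xi]}\|\zeta\|_{-1,\Omega}.\label{eq:HF}
\end{gather}
If $S_n\le2\epsilon$, then $\|y\|_{H^1}\le\omega^{-7}$ on $I$.
\end{lemma}

\begin{proof}
Use \eqref{eq:z}, or \eqref{eq:y} together with its $t$-derivative. By \eqref{eq:pt}, in both cases
$$\zeta_\xi+\mathcal A\zeta_t=\sigma'P_0\zeta+O(\kappa|\zeta|),\qquad \mathcal A_t=O(\kappa),\qquad \mathcal A-\diag(\nu_j^0)=O(\omega^{-1+7\theta}).$$
Here $P_0$ acts on $y$ and $y_t$ separately. Identities \eqref{eq:en} and \eqref{eq:MR} follow from \eqref{eq:P0}.

For \eqref{eq:HF}, let $\mathcal K=(1-\Omega^{-2}\partial_t^2)^{-1}$ and $\mathcal I=\Omega^{-2}\partial_t\mathcal K$. Then $\partial_t\mathcal I=\mathcal K-1$, and the norm of $\mathcal I$ on $L^2$ is at most $\Omega^{-1}$. Put $q=\langle\mathcal I\zeta_2,\zeta_4\rangle$. Write the equation as
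$$\zeta_{j,\xi}=-\nu_j^0\zeta_{j,t}-\partial_t\big((\mathcal A_{jj}-\nu_j^0)\zeta_j\big)+O\big((1+|\sigma'|)|\zeta|\big).$$
It gives
$$q'=(\nu_2^0-\nu_4^0)\langle(1-\mathcal K)\zeta_2,\zeta_4\rangle+O(\omega^{-1/2})\|\zeta\|^2 .$$
Solve this for $\langle\zeta_2,\zeta_4\rangle$, substitute in \eqref{eq:en}, and integrate. By \eqref{eq:sig},
$$\Big|\int\sigma'q'\,d\xi\Big|\le\Big(\sup|\sigma'|+\int|\sigma''|\Big)\Omega^{-1}\sup\|\zeta\|^2=o(1)\sup\|\zeta\|^2 .$$
Also $|\langle\mathcal K\zeta_2,\zeta_4\rangle|\le\|\zeta\|_{-1,\Omega}^2$. This proves \eqref{eq:HF}.

Finally, $z_t=y+O(|z||y|)$ and $|z_{tt}|\le C(|y|+|y_t|)$. Therefore
\begin{equation}\label{eq:int}
\|y\|^2\le C\|z_t\|^2\le C\|z\|\,\|z_{tt}\|\le C\|z\|\,\|y\|_{H^1}.
\end{equation}
Apply \eqref{eq:HF} to $\zeta=(y,y_t)$, for which $\|\zeta\|_{-1,\Omega}\le C\Omega\|y\|$. With \eqref{eq:int} and (P3) at $\xi_-$, this gives
$$\sup_I\|y\|_{H^1}\le4\omega_{k+1}^{-7}+C\Omega^2\epsilon\log\omega\le\omega^{-7}. \qedhere$$
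\end{proof}

Low frequencies will be measured by duality. Let $\vartheta$ be a smooth compactly supported function with $\vartheta(t)=t$ on $[-3,3]$. Define
$$\bar J=1+\vartheta(t)\,\partial_\xi\bar\lambda_1,\qquad \mathcal L\phi=\phi_\xi+\bar J\diag(\bar\nu_j)\phi_t+\sigma'(\bar P^c)^\top\phi .$$
By \eqref{eq:bar}, all $t$-derivatives of $\bar J$ are $O(a|\sigma'|)$. Moreover $\bar P^c=P_0+O(a)$ and $aV=o(1)$. So the energy estimates for $\phi,\dots,\partial_t^N\phi$ give, for $\Lambda\ge1$ and $\xi\le\xi_b$,
\begin{equation}\label{eq:adj}
e^{V(\xi)}\|\phi(\xi)\|_{N,\Lambda}\le Ce^{V(\xi_b)}\|\phi(\xi_b)\|_{N,\Lambda}+C\int_\xi^{\xi_b}e^{V}\|\mathcal L\phi\|_{N,\Lambda}\,d\xi' .
\end{equation}
We also use the Sobolev inequality $\|\phi\|_\infty+\Lambda^{-1}\|\phi_t\|_\infty\le C\Lambda^{1/2}\|\phi\|_{N,\Lambda}$.

\begin{lemma}[Conservative identity]\label{lem:cons}
Let $n$ be regular with $S_n\le2\epsilon$. There is a function $Q=(Q_2,Q_3,Q_4)$ such that for all smooth $\phi$ and all $\xi_b\in I$,
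\begin{equation}\label{eq:dual}
\Big[\int_0^2\phi\cdot z\,dt\Big]_{\xi_-}^{\xi_b}=\int_{\xi_-}^{\xi_b}\!\!\int_0^2\big(\mathcal L\phi\cdot z+\phi_t\cdot Q\big)\,dt\,d\xi+\mathcal R,
\end{equation}
where
\begin{gather*}
|\mathcal R|\le C\!\!\sum_{\xi=\xi_-,\xi_b}\!\!\|\phi\|_\infty\|z\|^2+C\int_{\xi_-}^{\xi_b}\big((1+|\sigma'|)\|\phi\|_\infty+\|\mathcal L\phi\|_\infty\big)\|z\|^2\,d\xi,\\
\|Q\|_{L^1(0,2)}\le C\|z\|^2+C|\sigma'|\,\|z\|\,\|z\|_{H^{-1}} .
\end{gather*}
In the gap, $Q_j=\sum_{k,l}q_{jkl}z_kz_l$ up to an error $O(\omega^{-5}\|z\|^2)$ in $L^1(0,2)$. The $q_{jkl}$ are constants, and $q_{jjj}=-\frac12(\nu_j^0)^3g_j$.
\end{lemma}

\begin{proof}
{\it Step 1: expansions of $w$ and $J$.} Put $\Delta=\omega^{-7}\|z\|$. Since $l_1\cdot u_t=0$, one has $|\bar l_1\cdot w|\le C\|w\|\|y\|$. Also $z_j=\bar\nu_j^{-1}\bar l_j\cdot w+O(|w|^2)$. As $\|y\|_{H^1}\le\omega^{-7}$, it follows that $\|w\|\le C\|z\|$. With \eqref{eq:int},
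$$\|w\|_\infty^2+\|w\|\|y\|+\|y\|^2\le C\Delta .$$
Hence, for any smooth covector $c$,
\begin{equation}\label{eq:w}
w=\sum_kz_k\bar e_k+O(\Delta),\qquad \int_0^tc(u)\cdot y\,dt'=\bar c\cdot z+O(\Delta).
\end{equation}
Integrate \eqref{eq:eta} and then \eqref{eq:J}, using integrating factors and \eqref{eq:w}. The result is $\eta=\sigma'(1+\bar c_1\cdot z)+O((1+|\sigma'|)\Delta)$ and
\begin{equation}\label{eq:Jexp}
J=\bar J(1-\bar c_2\cdot z)+O\Big(|\sigma'|\,\Big|\int_0^tz\,dt'\Big|+\omega^{-6}\|z\|\Big).
\end{equation}

{\it Step 2: the identity.} In the present coordinates the conservation law reads $(Ju)_t+(f(u)-\lambda_1u)_\xi=0$. Put $\mathcal F=f(u)-f(\bar u)-\lambda_1(u)w$. Using $J_t=\partial_\xi\lambda_1$, one finds
$$(Jw)_t+\mathcal F_\xi=(\lambda_1(u)-\bar\lambda_1)\,\sigma'\bar r_1 .$$
The right-hand side is annihilated by $\bar l_j$. Put $Z_j=\bar l_j\cdot\mathcal F$. Then $Z=z+O(|w|^2)$ and $\bar l_1\cdot\mathcal F=O(|w|^2)$. Therefore
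$$Z_{j,\xi}+\big(\bar J\bar\nu_jZ_j+Q_j\big)_t=\sigma'(\bar P^cZ)_j+O(|\sigma'||w|^2),\qquad Q_j:=J\,\bar l_j\cdot w-\bar J\bar\nu_jZ_j .$$
Multiply by $\phi_j$, sum, and integrate. There is no boundary term at $t=0$. At $t=2$ one has $z=0$, so $\bar l_j\cdot w=O(|w|^2)=O(\Delta^2)$. This gives \eqref{eq:dual} and the bound on $\mathcal R$.

{\it Step 3: the quadratic term.} One has $Q_j=(J-\bar J)\,\bar l_j\cdot w+O(|w|^2)$. Since $z$ is supported in $(0,1)$, duality gives $\|\int_0^tz\,dt'\|\le C\|z\|_{H^{-1}}$. The bound on $Q$ now follows from \eqref{eq:Jexp}.

In the gap, $\bar u=0$ and $\bar J=1$. With coefficients evaluated at $u=0$, Taylor's formula gives
$$Q_j=\big(J-1+\nu_j\nabla\lambda_1\cdot w\big)\,l_j\cdot w-\tfrac12\nu_j\,l_j\cdot f''(w,w)+O(|w|^3).$$
By \eqref{eq:w} and \eqref{eq:Jexp}, the first bracket is $\sum_k(\nu_j-\nu_k)(\nabla\lambda_1\cdot e_k)z_k+O(\omega^{-6}\|z\|)$. The sum contains no $z_j$ term, which gives the value of $q_{jjj}$.
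\end{proof}

\begin{lemma}[Upper bound]\label{lem:upper}
Let $n$ be regular with $S_n\le2\epsilon$. Then on $I$,
\begin{equation}\label{eq:upper}
\|z\|_{-N,\Omega}\le\omega^2\hat\epsilon^2e^V,\qquad \|z\|^2\le C\hat\epsilon^2\big(1+\omega^{-7}e^V\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $Y=\sup_Ie^{-V}\|z\|_{-N,\Omega}$. Combine \eqref{eq:HF} with the interpolation inequality $\|z\|_{-1,\Omega}\le\|z\|^{1-1/N}\|z\|_{-N,\Omega}^{1/N}$ and Young's inequality. Since $V$ is nondecreasing, this gives
$$\|z\|\le C\hat\epsilon+C(\log\omega)^{N/2}Ye^V .$$
Because also $\|z\|\le2\epsilon$,
\begin{equation}\label{eq:z2}
\|z\|^2\le C\hat\epsilon^2+C\epsilon(\log\omega)^{N/2}Ye^V .
\end{equation}
Now let $\mathcal L\phi=0$ with $\|\phi(\xi_b)\|_{N,\Omega}=1$. Use \eqref{eq:adj}, \eqref{eq:dual} and (P4) at $\xi_-$, and take the supremum over $\phi(\xi_b)$ and $\xi_b$. This yields
$$Y\le C\omega^{2/3}\hat\epsilon^2+C\Omega^{3/2}\log\omega\,\sup_Ie^{-V}\|z\|^2 .$$
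Insert \eqref{eq:z2}. The coefficient of $Y$ on the right is then $o(1)$, so $Y\le\omega^2\hat\epsilon^2$. The second inequality in \eqref{eq:upper} follows from \eqref{eq:z2}.
\end{proof}

\begin{lemma}[Growth]\label{lem:growth}
The number $\bar n$ is not regular with $S_{\bar n}\le2\epsilon$.
\end{lemma}

\begin{proof}
Suppose that it is. We test \eqref{eq:dual} with the adjoint of the resonant mode.

{\it Step 1: the resonant mode.} Put $E_{jk}=\exp\big(\mathrm i\omega(\nu_j^0-\nu_k^0)(\xi-\xi_*)\big)$ and consider the ordinary differential equations
\begin{equation}\label{eq:ode}
\Psi_2'=-\sigma'E_{24}\Psi_4,\qquad \Psi_3'=\beta\sigma'E_{34}\Psi_4,\qquad \Psi_4'=-\sigma'\big(E_{42}\Psi_2+\beta E_{43}\Psi_3\big).
\end{equation}
By the choice of $d$, both $\sigma'E_{24}$ and $\sigma'E_{42}$ equal $|\sigma'|(1+O(L))$.

Let $\Theta(\xi)=\int_{\xi_-}^\xi\sigma'E_{34}$. The contributions of successive transitions of $\sigma$ to $\Theta$ form a geometric sequence with ratio $-e^{\mathrm i\pi\tau}$, where $\tau=(\nu_3^0-\nu_4^0)/(\nu_2^0-\nu_4^0)\in(0,1)$. This ratio is not $1$, so $\Theta=O(a)$.

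Consequently $e^{-V}(1,\beta\Theta,1)$ solves \eqref{eq:ode} up to an error $O(L|\sigma'|e^{-V})$. The Hermitian part of the coefficient matrix of \eqref{eq:ode} has norm $|\sigma'|$. So the exact solution with the same value at $\xi_+$ satisfies
$$\Psi=e^{-V}\big((1,0,1)+O(L\log\omega)\big).$$

{\it Step 2: the test function.} Let $\bar X=\xi+t\bar\lambda_1(\xi)$ and
$$\phi^0_j=\exp\big(\mathrm i\omega(t-\nu_j^0(\bar X-\xi_*))\big)\,\Psi_j(\xi).$$
For $|t|\le3$, the $j$th component of $\mathcal L\phi^0$ is the same exponential multiplied by
$$\Psi_j'+\mathrm i\omega\bar J\big(\bar\nu_j(1-\nu_j^0\bar\lambda_1)-\nu_j^0\big)\Psi_j+\sigma'\sum_k\bar P^c_{kj}E_{jk}\,e^{\mathrm i\omega(\nu_j^0-\nu_k^0)t\bar\lambda_1}\Psi_k .$$
Take $\chi\in C_c^\infty(-3,3)$ equal to $1$ on $[0,2]$. By \eqref{eq:bar}, \eqref{eq:ode} and $a\le\omega a^2$,
$$\|\chi\mathcal L\phi^0\|_{N,\omega}\le C\omega a^2(1+|\sigma'|)e^{-V}.$$
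Solve $\mathcal L\phi^1=-\chi\mathcal L\phi^0$ with $\phi^1(\xi_+)=0$. Then \eqref{eq:adj} gives $\|\phi^1\|_{N,\omega}\le C\omega^{-1+6\theta}\log\omega\,e^{-V}$, and hence
$$\|\phi^1\|_\infty+\omega^{-1}\|\phi_t^1\|_\infty=o(1)\,e^{-V}.$$
The function $\phi=\phi^0+\phi^1$ satisfies, for $t\in[0,2]$,
$$\mathcal L\phi=0,\qquad |\phi|+\omega^{-1}|\phi_t|\le Ce^{-V}.$$

{\it Step 3: the small terms.} Apply \eqref{eq:dual} with $\xi_b=\xi_+$. Since $e^{V(\xi_+)}\ge\epsilon/\hat\epsilon^2$, the term at $\xi_+$ is $O(\hat\epsilon^2)$. Since $\|\chi\phi(\xi_-)\|_{N,\Omega}\le C$, condition (P4) shows that the term at $\xi_-$ is $O(\omega^{2/3}\hat\epsilon^2)$. By \eqref{eq:upper} and $\int|\sigma'|e^{-V}\le1$, one has $\mathcal R=O(\hat\epsilon^2)$.

Splitting frequencies at $\Omega$ gives $\|z\|_{H^{-1}}\le\Omega^{-1}\|z\|+C\|z\|_{-N,\Omega}$. With \eqref{eq:upper}, the pump therefore contributes
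\begin{align*}
\int_{\xi_*}^{\xi_+}\!\!\int_0^2|\phi_t||Q|&\le C\int_{\xi_*}^{\xi_+}e^{-V}\Big((\omega+|\sigma'|)\|z\|^2+\omega|\sigma'|\,\epsilon\,\|z\|_{-N,\Omega}\Big)d\xi\\
&\le C\omega\ell\,\hat\epsilon^2 .
\end{align*}
All of these terms are $o(\omega L\hat\epsilon^2)$. It follows that
\begin{equation}\label{eq:gap}
\int_{\xi_-}^{\xi_*}\!\!\int_0^2\phi_t\cdot Q\,dt\,d\xi=o(\omega L\hat\epsilon^2).
\end{equation}

{\it Step 4: the gap.} Here $V=0$ and $\|z\|\le C\hat\epsilon$. By \eqref{eq:z}, \eqref{eq:pt}, \eqref{eq:w} and \eqref{eq:Jexp},
$$\|(\partial_\xi+\nu_k^0\partial_t)z_k\|\le C\omega^{-5}\hat\epsilon .$$
Write $z^-=z(\xi_-,\cdot)$. Up to an error $o(\omega L\hat\epsilon^2)$, the integral in \eqref{eq:gap} is thus the sum over $j\in\{2,4\}$ and all $k,l$ of
$$\mathrm i\omega\,q_{jkl}\,e^{\mathrm i\omega\nu_j^0L}\int_0^L\!\!\int_\R e^{\mathrm i\omega(t-\nu_j^0s)}z^-_k(t-\nu_k^0s)\,z^-_l(t-\nu_l^0s)\,dt\,ds .$$
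By (P1), $z^-$ is supported in $(0,C\omega^{-3})$, since $L_{k+1}=\omega^{-3}$. There are four cases.
\begin{itemize}
\item If $k\ne l$, the two factors have disjoint supports for $s>C\omega^{-3}$. The term is $O(\hat\epsilon^2)$.
\item If $k=l\ne j$, the $s$-integrand is a constant of size $O(\hat\epsilon^2)$ times $e^{\mathrm i\omega(\nu_k^0-\nu_j^0)s}$. The term is again $O(\hat\epsilon^2)$.
\item If $j=k=l=4$, the term vanishes because $g_4=0$.
\item If $j=k=l=2$, the modulus of the term is
$$\omega L|q_{222}|\,\Big|\int e^{\mathrm i\omega t}z_2^-(t)^2\,dt\Big|=(1+o(1))\,\omega L|q_{222}|\,\|z_2^-\|^2 .$$
\end{itemize}
Since $g_2\ne0$ and $\|z_2^-\|\ge\hat\epsilon/2$, this contradicts \eqref{eq:gap}.
\end{proof}

\begin{lemma}[Low frequencies]\label{lem:low}
Let $n$ be regular with $S_n\le2\epsilon$. Put $\tilde\omega=\omega_{k-1}$ and $\tilde\Omega=\Omega_{k-1}$. Then $\|z\|_{-N,\tilde\Omega}\le\tilde\omega^{2/3}\epsilon^2$ on $I$.
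\end{lemma}

\begin{proof}
Let the matrix $\Pi(s)$ solve $\Pi'=-P^c(R(s))^\top\Pi$ with $\Pi(0)=\mathrm{Id}$. Use \eqref{eq:dual} with $\phi=\Pi(\sigma(\xi))\psi(t)$, where $\|\psi\|_{N,\tilde\Omega}=1$. Then $\mathcal L\phi=\bar J\diag(\bar\nu_j)\phi_t$, so
$$\|\mathcal L\phi\|_{N-1,\tilde\Omega}\le C\tilde\Omega,\qquad \|\phi\|_\infty\le C\tilde\Omega^{1/2},\qquad \|\phi_t\|_\infty+\|\mathcal L\phi\|_\infty\le C\tilde\Omega^{3/2}.$$
Both $I$ and the support of $z$ have length at most $CL=C\tilde\omega^{-3}$. In particular $\|z\|_{H^{-1}}\le C\|z\|_{L^1}\le CL^{1/2}\epsilon$, and $\tilde\Omega L^{1/2}\le1$. With $Y=\sup_I\|z\|_{-N,\tilde\Omega}$ one obtains
$$Y\le C\hat\epsilon+C\tilde\Omega L\sup_I\|z\|_{1-N,\tilde\Omega}+C\tilde\Omega^{1/2}\epsilon^2\log\omega .$$
By interpolation and Young's inequality, the middle term is at most $\frac12Y+C(\tilde\Omega L)^N\epsilon$. Finally $(\tilde\Omega L)^N\le\tilde\omega^{-N}=\epsilon$ and $\hat\epsilon\le\epsilon^2$. Hence $Y\le C\tilde\Omega^{1/2}\epsilon^2\log\omega\le\tilde\omega^{2/3}\epsilon^2$.
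\end{proof}

\subsection{The infinite cascade}

The cascade is started by a single weak sound pulse.

\begin{lemma}[Seed]\label{lem:seed}
For every $k\ge0$ there is a datum prepared at level $k$ whose solution has $C^1$ norm at most $\omega_k^{-7}$.
\end{lemma}

\begin{proof}
Let $\psi$ be the $N$th derivative of a function in $C_c^\infty(1,2)$, with $\|\psi\|=1$. Put $s(t)=\epsilon_k\omega_k^{1/2}\psi(\omega_kt)$. Let $R_2$ be the integral curve of $e_2$ through $0$, and put
$$X(t)=\xi_k+\int_0^t\lambda_1(R_2(s(t')))\,dt' .$$
For each $t_0\in\R$, set $u=R_2(s(t_0))$ on the straight line through $(X(t_0),t_0)$ with speed $\lambda_2(R_2(s(t_0)))$. Since $|s'|\le C\omega_k^{-17/2}$, these lines do not cross for $t\in[0,2]$. They define a smooth simple wave with the stated $C^1$ bound. Its datum has compact support in $(\xi_k-C/\omega_k,\xi_k)\subset(0,\xi_k)$, and $X$ is its $1$-characteristic from $\xi_k$.

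On this characteristic $y=(s',0,0)$ and $z=(s,0,0)+O(s^2)$, which gives (P1)--(P3). Moreover,
$$\|z\|_{-N,\Omega_{k-1}}\le C(\Omega_{k-1}/\omega_k)^N\epsilon_k+C\Omega_{k-1}^{1/2}\epsilon_k^2\le C\Omega_{k-1}^{1/2}\epsilon_k^2 ,$$
which gives (P4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
{\it Step 1: the sequences.} Given $m$, take the seed at level $m+1$ and apply Theorem \ref{thm:stage} for $k=m,m-1,\dots,0$. Let $\sigma^m$ be the sum of the pumps so obtained, and let $u^{\rm II}_m$ be the resulting smooth solution. Adding a pump does not change the solution to its left. So $u^{\rm II}_m$ satisfies (P1)--(P2) on $\xi=\xi_k$, and \eqref{eq:pt} in stage $k$, for every $k\le m$.

Let $u^{\rm I}_m$ be the simple wave
$$u=R(\sigma^m(\xi)),\qquad x=\xi+t\,\lambda_1\big(R(\sigma^m(\xi))\big).$$
It is smooth for $t\in[0,2]$ by \eqref{eq:bar}. The two data differ only by the seed, which is supported in $(0,\xi_{m+1})$. By finite speed of propagation, all supports lie in a fixed compact set.

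{\it Step 2: compactness.} For both solutions, $\frac12\le J\le2$ and $|u_t|\le C\omega_0^{-7}$. In stage $k$ one has $|u|\le Ca_k$ and $|u_\xi|\le C\omega_k^{4\theta}$. Outside the stages, $|u|+|u_\xi|\le C\omega_0^{-7}$. Thus stage $k$ contributes at most $C\min\{a_k,\omega_k^{4\theta}|\xi-\xi'|\}$ to $|u(\xi,t)-u(\xi',t)|$.

The map $(\xi,t)\mapsto(x,t)$ is uniformly bi-Lipschitz. Fixing $\alpha'\in(\alpha,1-4\theta)$, one gets
$$\|u\|_{C^{\alpha'}([0,2]\times\R)}\le C\omega_0^{-7}+C\sum_{k\ge0}\omega_k^{-(1-\alpha'-4\theta)}=o(1).$$
This proves (i) for large $\omega_0$. Along a subsequence, both sequences converge in $C^\alpha$ to weak solutions $u^{\rm I}$ and $u^{\rm II}$. This gives (iii) as well.

The $1$-characteristic from $\xi_k$ stays within $C\omega_k^{-7}$ of the line $x=\xi_k$. Therefore the gradients are bounded, uniformly in $m$, on each set $\{x\ge c\}$ with $c>0$. On $\{x\le0\}$, $u^{\rm I}_m$ vanishes and $u^{\rm II}_m$ equals the seed wave, which tends to zero. This proves (ii).

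{\it Step 3: the limits differ.} Suppose that $u^{\rm I}(t_1)=u^{\rm II}(t_1)$ for some $t_1>0$. Work in the variables $(x,t)$ on $\{x\ge\xi_k\}$, where both solutions are Lipschitz. Their difference $\delta u$ satisfies
$$\delta u_t+f'(u^{\rm I})\,\delta u_x=O(|\delta u|).$$
On the line $x=\xi_k$ one has $u^{\rm I}=0$, so all characteristic speeds there are nonnegative. Hence the quantity
$$\mathcal N(t)=\sum_{i=1}^4\int_{\xi_k}^\infty\big(l_i(u^{\rm I})\cdot\delta u\big)^2dx$$
satisfies $\mathcal N'\ge-C_k\mathcal N$. Since $\mathcal N(t_1)=0$, it vanishes on $[0,t_1]$.

As $k$ is arbitrary, $u^{\rm II}=u^{\rm I}$ for $t\le t_1$. In particular $z(u^{\rm II})=0$ for $t\le t_1$. Now choose $k$ with $2\nu_2^0\xi_k\le t_1$. By (P1) and (P2),
$$\sup_{t\le t_1,\ x\in\R}|z(u_m^{\rm II})|\ge\epsilon_k/2\qquad\text{for all }m\ge k .$$
This contradicts uniform convergence and proves (iv).
\end{proof}

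\section{Consequences for numerical schemes}\label{sec:schemes}

Fix $\alpha$, $T$, $\varepsilon_0$ and the solutions of Theorem \ref{thm:main}. Let $K$ be a compact interval outside which they all equal $\bU_b$, and put
$$\delta=\tfrac14\|\bU^{\rm I}(T)-\bU^{\rm II}(T)\|_{L^1(K)}>0 .$$

A \emph{scheme} on a given mesh is a map $\mathsf S$ that assigns to each continuous datum near $\bU_b$, with the given constant $B_1$, an approximation in $L^1_{loc}(\R)$ of the solution at time $T$. It is only required to have one of the following two properties.
\begin{itemize}
\item[(S1)] $\mathsf S$ is continuous from the supremum norm to $L^1_{loc}$.
\item[(S2)] $\mathsf S$ depends only on the values of the datum on a locally finite set of points.
\end{itemize}
The first-order Lax--Friedrichs scheme of \cite{WT} with exact initial cell averages satisfies (S1). Indeed, it is PCP for $\Delta t\le\Delta x$, so each step evaluates $\boldsymbol F$ only in $\mathcal G$, where $\boldsymbol F$ is continuous. Every finite difference, finite volume or discontinuous Galerkin method initialized by point values or by a fixed quadrature rule satisfies (S2). This holds whatever its order, numerical flux, limiters and time discretization may be.

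\subsection{No uniform convergence}

\begin{theorem}[Convergence barrier]\label{thm:barrier}
For every scheme $\mathsf S$ and all sufficiently large $m$, at least one of the two smooth solutions $\bU=\bU^{\rm I}_m$, $\bU=\bU^{\rm II}_m$ satisfies
$$\|\mathsf S(\bU(0))-\bU(T)\|_{L^1(K)}\ge\delta .$$
In particular, no family of schemes has an error bound that tends to zero with $\Delta x$ uniformly over the smooth solutions with $\|\bU-\bU_b\|_{C^\alpha}\le\varepsilon_0$.
\end{theorem}

\begin{proof}
The two data converge uniformly to the same limit, and they differ only on $(0,x_m)$. Under (S1), the distance in $L^1(K)$ between the two numerical solutions therefore tends to zero. Under (S2), the interval $(0,x_m)$ eventually contains no sampling point, so the two numerical solutions coincide.

In both cases their distance is at most $\delta$ for large $m$, while the two exact solutions are at least $3\delta$ apart. The triangle inequality gives the claim.
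\end{proof}

\subsection{One solution for all schemes}

Call a scheme \emph{explicit and uniform} if it commutes with integer translations and has a bounded domain of dependence at time $T$. This covers explicit methods with a local stencil and a fixed time step on any mesh $\Delta x=1/n$.

\begin{theorem}[A universal counterexample]\label{thm:universal}
There is a $C^\infty$ solution $\bU^*$ of \eqref{eq:RMHD} on $[0,T]\times\R$, with values in $\mathcal G$ and $\|\bU^*-\bU_b\|_{C^\alpha}\le4\varepsilon_0$, such that every explicit and uniform scheme satisfies
$$\sup_{i\in\mathbb Z}\|\mathsf S(\bU^*(0))-\bU^*(T)\|_{L^1(i+K)}\ge\delta .$$
\end{theorem}

\begin{proof}
List the solutions $\bU^{\rm I}_1,\bU^{\rm II}_1,\bU^{\rm I}_2,\bU^{\rm II}_2,\dots$. Translate them by integers so that the translates of $K$ are separated by distances that are at least one and tend to infinity. Let $\bU^*$ equal these copies on the translates of $K$, and $\bU_b$ elsewhere. It is a smooth solution and satisfies the stated bound.

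For a given scheme and large $m$, the numerical domain of dependence of the interval carrying a copy with index $m$ meets no other copy. Theorem \ref{thm:barrier} then applies to the two copies with index $m$.
\end{proof}

\subsection{No stable selection}

\begin{corollary}\label{cor:sel}
Let $\mathsf S_n$ be any sequence of approximation procedures that converges in $L^1(K)$ at time $T$ for each smooth solution equal to $\bU_b$ outside $K$. Then there are smooth data $\boldsymbol V_n\to\bU^{\rm I}(0)$ in $C^\alpha$ for which $\mathsf S_n(\boldsymbol V_n)$ converges to $\bU^{\rm I}(T)$. There are other such data for which it converges to $\bU^{\rm II}(T)$, and others for which it has no limit.
\end{corollary}

\begin{proof}
Choose $m(n)\to\infty$ so slowly that the errors of $\mathsf S_n$ for both $\bU^{\rm I}_{m(n)}$ and $\bU^{\rm II}_{m(n)}$ tend to zero. Take $\boldsymbol V_n$ to be $\bU^{\rm I}_{m(n)}(0)$, or $\bU^{\rm II}_{m(n)}(0)$, or the two alternately.
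\end{proof}

Thus no regularization that is consistent with smooth solutions selects a solution in a way that is stable under vanishing $C^\alpha$ perturbations of the data.

\begin{remark}
The solutions above are also plane-symmetric solutions of the two- and three-dimensional equations, with $\nabla\cdot\bB=0$ exactly. Those of Theorem \ref{thm:main} can be extended periodically. Theorem \ref{thm:barrier} therefore holds in every dimension, and no treatment of the divergence constraint can remove it.
\end{remark}

\section{Conclusions}\label{sec:con}

Staying in the admissible state set keeps the RMHD equations hyperbolic, but it does not make them stable. Near every rest state with $c_s<c_A$, the map from smooth data to smooth solutions has no continuous extension to any $C^\alpha$ ball with $\alpha<1$. One small H\"older datum has two shock-free, isentropic solutions, and both are limits of smooth solutions. Consequently, preservation of the physical constraints, conservation, entropy stability and a divergence-free magnetic field cannot together yield an error bound in terms of H\"older norms. A convergence theory has to use stronger information, such as a Lipschitz bound or a bound on the total variation.

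Two questions are not settled here. First, it is not proved that a particular scheme diverges for one fixed, compactly supported datum. The datum of Theorem \ref{thm:universal} is fixed but not compactly supported, and the data of Corollary \ref{cor:sel} depend on the mesh. Second, the construction needs the Alfv\'en wave to be the fastest wave, so it does not cover states with $c_s\ge c_A$.

\end{document}
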